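\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\bd}{bd}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title{Extragradient Method on Perturbed Problems:\\ Error Bounds and Smoothed Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

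\begin{abstract}
We study the extragradient method on convex problems and monotone inclusions whose data carry a small Gaussian noise. We prove that every monotone operator, after a random shift of standard deviation $\sigma$, satisfies a Lipschitz error bound on a prescribed compact set $K$. With probability $1-\delta$ the constant is $O(w(K)/(\sigma\delta))$, where $w(K)$ is the Gaussian width. This estimate is otherwise independent of the dimension, holds uniformly over all operators, and is optimal for every convex $K$ up to an absolute factor. For minimization problems we obtain the corresponding quadratic growth estimate with the exact constant. As a consequence, the extragradient method, the primal-dual hybrid gradient method and ADMM have polynomial smoothed complexity on conic programs over any closed convex cone, including semidefinite programs: with probability $1-\delta$, if the program has a primal-dual solution, they reach accuracy $\varepsilon$ in $\mathrm{poly}(m,n,1/\sigma,1/\delta)\log(2/\varepsilon)$ iterations. We prove similar results for matrix games and for norm regularized least squares, with or without exact line search.
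\end{abstract}

\section{Introduction}

We show that a small amount of noise in the data makes the extragradient method converge linearly, from the first iteration and at an explicit rate, on an arbitrary monotone problem.

Monotone inclusions cover composite convex minimization, conic programming and zero-sum games. Large instances are usually solved by first order methods such as the extragradient method of Korpelevich \cite{Kor}, the primal-dual hybrid gradient method (PDHG) \cite{CP} or the alternating direction method of multipliers (ADMM). Nguyen, Pauwels, Richard and Suter \cite{NPRS} introduced a proximal extragradient method with two step sizes (EEG) and expressed its complexity through a Kurdyka-\L ojasiewicz inequality, in the line of the error bound theory of \cite{LT,Tseng,BNPS}. On random least squares instances with one norm regularization, they observed that methods without acceleration were competitive with FISTA \cite{BT}, and they left open how general this behavior is.

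A complexity estimate of this type is only as good as the exponent and the constant of the error bound, and these are rarely known. In the worst case they are poor. For linear programs the constant can be arbitrarily large in a fixed dimension. For semidefinite programs the exponent can be exponentially small \cite{Sturm}, and the resulting rates are sublinear \cite{BLT}. The worst case residual after $k$ iterations is of order $k^{-1/2}$ for the extragradient method \cite{GPDO}, and no better for ADMM \cite{CSYZZ}.

On typical problems the situation is qualitatively better. By Mignot's theorem \cite{Mignot}, almost every shift of a maximal monotone operator satisfies a local Lipschitz error bound. Rockafellar \cite{Rock} deduced generic linear convergence of the proximal point method; see \cite{DIL} for semialgebraic problems. Local linear convergence of ADMM and PDHG on semidefinite and conic programs was recently established under conditions such as strict complementarity \cite{KJY,Jiang,DLY}. These results do not bound the rate, or the time at which it sets in, in terms of the size of the problem.

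Smoothed analysis \cite{ST} asks for such bounds when an arbitrary instance is slightly perturbed at random. The closest results that we know concern polyhedral problems. Anagnostides and Sandholm \cite{AS} proved polynomial smoothed complexity for the extragradient method and related methods on matrix games. Xiong \cite{Xiong} proved a polynomial bound for restarted PDHG on a random model of linear programs. Both arguments study a random submatrix attached to the support of the solution. We are not aware of a comparable result for semidefinite programs or general convex problems.

Our main result shows that monotonicity alone is enough. Let $A$ be a monotone operator, let $K$ be compact, and let $v$ be Gaussian with arbitrary mean and covariance $\sigma^2I$. With probability at least $1-\delta$, any solution $x^*\in K$ of $v\in A(x^*)$ satisfies
\begin{equation}\label{intro}
\|x-x^*\|\le \frac{3000\,w(K)}{\sigma\delta}\,\dist(v,A(x))\qquad\text{for all }x\in K.
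\end{equation}
The Gaussian width $w(K)$ is at most $\sqrt n$ for the Euclidean unit ball, and at most $\sqrt{2\log 2n}$ for the simplex or the unit ball of the one norm. The dependence on $w(K)$, $\sigma$ and $\delta$ is optimal. The perturbation is a model of the input and adds no curvature: a linear program remains a linear program, with the same constraint matrix.

Explicit linear rates for unmodified algorithms follow from \eqref{intro}. We also treat models in which the matrices are perturbed, and obtain polynomial smoothed complexity for conic programs over an arbitrary closed convex cone and for least squares with an arbitrary norm as regularizer. For convex minimization over a bounded domain, the expected objective gap of EEG is $O(1/k^2)$, the order that FISTA guarantees in the worst case.

Inequality \eqref{intro} can be read as a quantitative form of Mignot's theorem, or as a continuous analogue of the isolation lemmas of combinatorial optimization \cite{MVV,BV}. Its proof draws on two classical ideas. Monotone maps have bounded variation because their graphs have finite area \cite{AA}, and difference quotients are controlled by a maximal function of the derivative. Implemented with balls and covering lemmas, these ideas lose factors exponential in the dimension. We prove Gaussian versions with no such loss. The change of variables that we use is familiar from monotone shifts on Wiener space \cite{UZ} and is related to the Wills functional \cite{Vitale}. The argument for quadratic growth adapts the convex envelope technique of elliptic regularity \cite{CC}. The bound on the size of conic solutions adapts the row by row argument of Dunagan, Spielman and Teng \cite{DST}.

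\paragraph{Structure of the paper.}
Section \ref{sec2} describes the model and collects the tools. Section \ref{sec3} recalls the method and contains the main results: the error bound in subsection \ref{subEB}, quadratic growth and optimality of the estimates in subsection \ref{subQG}, and the complexity of EEG in subsection \ref{subCX}. Section \ref{sec4} deals with conic programs, regularized least squares and matrix games.

\section{Problem Setting and Some Preliminaries}\label{sec2}

\subsection{Problem Setting}
We consider the inclusion
\begin{equation}\label{P}\tag{$\mathbf P_v$}
v\in A(x):=G(x)+\partial g(x),\qquad x\in\R^n,
\end{equation}
under the following assumptions.
\begin{itemize}
\item $G\colon\R^n\to\R^n$ is monotone and $L$-Lipschitz continuous, with $L>0$.
\item $g\colon\R^n\to\left]-\infty,+\infty\right]$ is proper, convex and lower semicontinuous.
\item $v=\bar v+\sigma\xi$, where $\bar v\in\R^n$, $\sigma>0$ and $\xi$ is a standard Gaussian vector.
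\end{itemize}
The vector $v$ is drawn once, and the algorithm is then run on \eqref{P}. If $G=\nabla f$, the problem is to minimize $F_v:=F-\langle v,\cdot\rangle$, where $F=f+g$. Throughout, $\|\cdot\|$ is the Euclidean norm or the associated operator norm, and $\delta,\varepsilon\in\left]0,1\right[$.

\subsection{Monotone Operators and Error Bounds}
A subset of $\R^n\times\R^n$ is monotone if $\langle x-x',u-u'\rangle\ge0$ for any two of its elements $(x,u)$, $(x',u')$. A set-valued operator is monotone if its graph is. We write $N_C$ for the normal cone to a closed convex set $C$, and $\Pi_C$ for the projection. We use two classical facts.
\begin{description}
\item[(M1)] If $K$ is nonempty, compact and convex, $\Gamma\subset K\times\R^n$ is monotone and $u\in\R^n$, then $\Gamma\cup\{(x,u)\}$ is monotone for some $x\in K$ \cite{DF}.
\item[(M2)] The points at which a monotone operator has more than one value form a Lebesgue null set \cite{AA}.
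\end{description}

\begin{definition}
Let $K\subset\R^n$ be nonempty and compact. The \emph{error bound constant} $\kappa(v)$ of an operator $A$ on $K$ is the smallest $t\ge0$ such that
$$\|x-x^*\|\le t\|u-v\|\quad\text{whenever }x,x^*\in K,\ v\in A(x^*),\ u\in A(x).$$
It is $+\infty$ if there is no such $t$. For a lower semicontinuous $F\colon\R^n\to\left]-\infty,+\infty\right]$ which is finite somewhere on $K$, the \emph{growth constant} $\mu(v)$ is the supremum of the numbers $\mu\ge0$ for which some $x^*\in K$ satisfies
$$F_v(x)\ge F_v(x^*)+\frac\mu2\|x-x^*\|^2\quad\text{for all }x\in K.$$
\end{definition}
If $\kappa(v)<\infty$, there is at most one solution in $K$.

\subsection{Gaussian Analysis}
Let $\gamma$ be the density of $\xi$. The Gaussian width of a nonempty compact set $K$ is
$$w(K):=\E\, h_K(\xi),\qquad h_K(u):=\max_{x\in K}\langle x,u\rangle .$$
It is unchanged by translation and by passing to the convex hull. Comparison with a pair of points gives $\diam K\le\sqrt{2\pi}\,w(K)$. The Ornstein-Uhlenbeck semigroup and its ergodic maximal function are
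$$T_\tau\varphi(u):=\E\,\varphi\big(e^{-\tau}u+\sqrt{1-e^{-2\tau}}\,\xi\big),\qquad
\varphi^*(u):=\sup_{S>0}\frac1S\int_0^ST_\tau\varphi(u)\,d\tau .$$
We need the following known results.
\begin{description}
\item[(G1)] For a bounded Lipschitz vector field $X$, integration by parts gives $\E\langle X(\xi),\xi\rangle=\E\dv X(\xi)$.
\item[(G2)] If $\varphi$ is $\ell$-Lipschitz and $\theta\in\R$, then $\E e^{\theta\varphi(\xi)}\le\exp(\theta\,\E\varphi(\xi)+\theta^2\ell^2/2)$ \cite[Theorem 5.5]{BLM}.
\item[(G3)] If $\varphi$ is Lipschitz, then $\E|\varphi(\xi)-\E\varphi(\xi)|\le\sqrt{\pi/2}\;\E\|\nabla\varphi(\xi)\|$ \cite{Pisier}.
\item[(G4)] If $\varphi\ge0$ is bounded and continuous, then $\PP(\varphi^*(\xi)>t)\le\E\varphi(\xi)/t$ for $t>0$. This is Hopf's maximal ergodic inequality \cite{Krengel} for the Markov operators $T_\tau$, which preserve the Gaussian measure. The continuous time form follows from the discrete one by Riemann sums.
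\item[(G5)] If $S\subset\R^n$ is closed and convex and $\rho>0$, then $\PP(\dist(\bar v+\sigma\xi,\bd S)<\rho)\le 8n^{1/4}\rho/\sigma$. This is Ball's bound $4n^{1/4}$ on the Gaussian perimeter of convex sets \cite{Ball}, integrated over the inner and outer parallel sets of $S$.
\end{description}

\section{Extragradient Method, Error Bounds and Complexity}\label{sec3}

\subsection{Extragradient Method}
Put $G_v:=G-v$. From $x_0\in\dom g$, and with positive step sizes $s_k,\alpha_k$, the method of \cite{NPRS} applied to \eqref{P} reads
$$\text{(EEG)}\qquad
\begin{cases}
y_k=\prox_{s_kg}\big(x_k-s_kG_v(x_k)\big),\\
x_{k+1}=\prox_{\alpha_kg}\big(x_k-\alpha_kG_v(y_k)\big).
\end{cases}$$
We consider two conditions on the step sizes.
\begin{description}
\item[(C1)] There are $\alpha_-,\eta>0$ such that $\alpha_k\ge\alpha_-$ and $|\alpha_k/s_k-1|+\alpha_kL\le1-\eta$ for all $k$.
\item[(C2)] $G=\nabla f$, $s_k=s\le1/(2L)$, and $\alpha_k$ is chosen so that $F_v(x_{k+1})$ is no larger than it would be with $\alpha_k=s$.
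\end{description}
Condition (C2) includes the constant step size and the exact line search over $\alpha_k$ proposed in \cite{NPRS}.

\subsection{Basic Properties}
The next two propositions turn an error bound into a rate. The arguments are standard, see \cite{Tseng,NPRS}, and we include them to fix the constants.

\begin{proposition}[Contraction]\label{contraction}
Assume (C1) and let $x^*$ solve \eqref{P}. Then $\|x_k-x^*\|$ is nonincreasing. If $t>0$ and $\|x_{k+1}-x^*\|\le t\dist(v,A(x_{k+1}))$, then
$$\Big(1+\frac{\eta\alpha_-^2}{5t^2}\Big)\|x_{k+1}-x^*\|^2\le\|x_k-x^*\|^2 .$$
\end{proposition}
\begin{proof}
Drop the index $k$, and write $x^+=x_{k+1}$, $p=x-y$, $q=y-x^+$. The optimality conditions of the two proximal steps give
\begin{align*}
g(x^+)-g(x^*)+\langle G_v(y),x^+-x^*\rangle&\le\alpha^{-1}\langle x-x^+,x^+-x^*\rangle,\\
g(y)-g(x^+)+\langle G_v(x),y-x^+\rangle&\le s^{-1}\langle p,q\rangle .
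\end{align*}
By monotonicity, $g(y)-g(x^*)+\langle G_v(y),y-x^*\rangle\ge0$. Adding the two inequalities and multiplying by $2\alpha$, we get
\begin{align*}
0&\le\|x-x^*\|^2-\|x^+-x^*\|^2-\|p+q\|^2+\frac{2\alpha}s\langle p,q\rangle+2\alpha L\|p\|\|q\|\\
&\le\|x-x^*\|^2-\|x^+-x^*\|^2-\eta(\|p\|^2+\|q\|^2).
\end{align*}
The vector $(p+q)/\alpha+G(x^+)-G(y)$ belongs to $A(x^+)-v$ and has norm at most $(\|p\|+2\|q\|)/\alpha$. Hence $\dist(v,A(x^+))^2\le5(\|p\|^2+\|q\|^2)/\alpha^2$, and the result follows.
\end{proof}

\begin{proposition}[Descent]\label{descent}
Assume (C2), let $x^*$ minimize $F_v$, and put $\Delta_k=F_v(x_k)-F_v(x^*)$. Then
\begin{equation}\label{desc}
\Delta_{k+1}\le(1-\theta)\Delta_k+\frac{\theta^2}{2s}\|x_k-x^*\|^2\qquad\text{for all }\theta\in[0,1].
\end{equation}
If $\Delta_k\ge\frac\mu2\|x_k-x^*\|^2$ with $\mu>0$, then $\Delta_{k+1}\le\big(1-\frac14\min\{1,s\mu\}\big)\Delta_k$.
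\end{proposition}
\begin{proof}
Let $\hat x$ be the point obtained with $\alpha_k=s$. The proximal inequality, the descent lemma at $y_k$ and the convexity of $f$ give, for every $z$,
$$F_v(\hat x)\le F_v(z)+\frac1{2s}\big(\|x_k-z\|^2-\|\hat x-z\|^2-\|x_k-\hat x\|^2\big)+\frac L2\|\hat x-y_k\|^2.$$
Since $\prox_{sg}$ is nonexpansive, $\|\hat x-y_k\|\le\frac12\|x_k-y_k\|$, and therefore $\|\hat x-y_k\|\le\|x_k-\hat x\|$. Thus $F_v(x_{k+1})\le F_v(z)+\|x_k-z\|^2/(2s)$. Take $z=x_k+\theta(x^*-x_k)$ to obtain \eqref{desc}, and then $\theta=\frac12\min\{1,s\mu\}$.
\end{proof}

\subsection{Error Bound under Gaussian Perturbation}\label{subEB}
The constant $\kappa(v)$ is a pointwise Lipschitz constant of the inverse of $A$, which is again monotone. We first estimate such constants for smooth maps. In the next two lemmas, $K$ is compact and convex, $w=w(K)>0$, and $M\colon\R^n\to K$ is monotone and $C^1$, with bounded Jacobian $DM$. Monotonicity gives $\dv M\ge0$. We put
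$$\varphi:=\dv M+\|DM\|,\qquad W(u):=\max_{x,x'\in K}\langle x-x',u\rangle .$$
Note that $W\ge0$ and $\E W(\xi)=2w$.

The divergence does not see the skew-symmetric part of $DM$. We control that part by a volume argument.

\begin{lemma}[Mean size of the Jacobian]\label{mean}
We have $\E\dv M(\xi)\le w$ and $\E\|DM(\xi)\|\le6w$. In particular, $\E\varphi(\xi)\le7w$.
\end{lemma}
\begin{proof}
By (G1), $\E\dv M(\xi)=\E\langle M(\xi),\xi\rangle\le w$.

For the second bound, translate $K$ and $M$ so that $0\in K$. Let $\theta=1/(3w)$ and $\Phi=I+\theta M$. For every vector $h$, monotonicity gives
$$\|D\Phi\,h\|^2\ge\|h\|^2+\theta^2\|DM\,h\|^2.$$
So all singular values of $D\Phi$ are at least $1$, and the largest is at least $\theta\|DM\|$. Hence
$$|\det D\Phi|\ge\theta\|DM\|.$$
If $z=\Phi(u)$, then $\|u\|^2\ge\|z\|^2-2\theta\langle M(u),z\rangle$, so that $\gamma(u)\le\gamma(z)e^{\theta h_K(z)}$. The map $\Phi$ is injective, and $h_K$ is $\sqrt{2\pi}\,w$-Lipschitz. A change of variables and (G2) give
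$$\theta\,\E\|DM(\xi)\|\le\int|\det D\Phi(u)|\,\gamma(u)\,du\le\E e^{\theta h_K(\xi)}\le e^{1/3+\pi/9}<2.\qedhere$$
\end{proof}

The second lemma bounds an increment of $M$ by a single Gaussian average of $\varphi$. Its constant is free of the dimension because it only estimates scalar projections of $M$.

\begin{lemma}[Pointwise estimate]\label{pointwise}
Let $\tau>0$ and $r=\sqrt{1-e^{-2\tau}}$. If $\|u'-u\|\le r$, then
$$\|M(u')-M(u)\|\le52\,r\,\big(T_\tau\varphi(u)+W(u)\big).$$
\end{lemma}
\begin{proof}
Put $Z=e^{-\tau}u+r\xi$, $X=M(Z)-M(u)$, $d=M(u')-M(u)$ and $h=(u'-u)/r$. Thus $\|h\|\le1$. Put also
$$I_1=r\,\E\dv M(Z)+rW(u),\qquad I_2=r\,\E\|DM(Z)\| .$$
Monotonicity gives $\langle X,Z-u\rangle\ge0$ and $\langle X-d,Z-u'\rangle\ge0$. The vectors $X$ and $X-d$ are differences of points of $K$, and $1-e^{-\tau}\le r^2$. After division by $r$, the two inequalities therefore imply
\begin{equation}\label{two}
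q:=\langle X,\xi\rangle+rW(u)\ge0,\qquad \langle d,\xi-h\rangle\le q-\langle X,h\rangle .
\end{equation}
By (G1), $\E q=I_1$.

We claim that, for every unit vector $e$,
\begin{equation}\label{proj}
\E|\langle X,e\rangle|\le3I_1+4I_2 .
\end{equation}
Let $\psi=\langle X,e\rangle$. Let $\chi$ be the continuous function equal to $0$ on $\left]-\infty,-1\right]$, equal to $1$ on $\left[1,\infty\right[$, and affine in between. We evaluate $\chi$ and $\chi'$ at $\langle\xi,e\rangle$. Applying (G1) to the field $\chi X$ gives
$$\E[\psi\chi']=\E[q\chi]-\E\big[\big(r\dv M(Z)+rW(u)\big)\chi\big].$$
Both expectations on the right lie in $[0,I_1]$, so $|\E[\psi\chi']|\le I_1$. By (G3), $\E|\psi-\E\psi|\le\sqrt{\pi/2}\,I_2$. Since $0\le\chi'\le\frac12$ and $\E\chi'\ge\frac13$, we obtain
$$\tfrac13|\E\psi|\le I_1+\tfrac12\sqrt{\pi/2}\,I_2 .$$
Hence $\E|\psi|\le3I_1+\frac52\sqrt{\pi/2}\,I_2$, which proves \eqref{proj}.

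By \eqref{two}, the positive part of $\langle d,\xi-h\rangle$ is at most $q+|\langle X,h\rangle|$. Its expectation is at least $\|d\|\,\E(\xi_1-1)_+\ge\|d\|/13$. Thus $\|d\|\le52(I_1+I_2)$, as required.
\end{proof}

We can now prove the main result. It does not use the decomposition $A=G+\partial g$.

\begin{theorem}[Smoothed error bound]\label{main}
Let $A$ be any monotone operator on $\R^n$ with closed graph, let $K$ be nonempty and compact, and let $v=\bar v+\sigma\xi$. Then
$$\PP\big(\kappa(v)>t\big)\le\frac{3000\,w(K)}{\sigma t}\qquad\text{for all }t>0 .$$
\end{theorem}
\begin{proof}
The set $\{\kappa>t\}$ is a projection of a countable union of compact sets, so it is measurable. Replacing $A$ by $(A-\bar v)/\sigma$, we may assume $v=\xi$. Replacing $K$ by its convex hull can only increase $\kappa$, so we assume that $K$ is convex. We may also assume $w=w(K)>0$ and $t>6w$, since otherwise there is nothing to prove.

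\emph{Step 1: smooth maps.} Let $M$ be as in the two lemmas and put
$$\ell_M(u):=\sup_{u'\ne u}\frac{\|M(u')-M(u)\|}{\|u'-u\|}.$$
Fix $u'\ne u$ and let $a=\|u'-u\|$. If $a>1/2$, the quotient is at most $2\diam K\le6w$. If $a\le1/2$ and $\tau\in[a^2,2a^2]$, then $\tau\le1-e^{-2\tau}\le2\tau$, so the number $r$ of Lemma \ref{pointwise} lies in $[a,2a]$. The quotient is then at most $104(T_\tau\varphi(u)+W(u))$. Averaging over $\tau\in[a^2,2a^2]$, we find
$$\ell_M(u)\le\max\big\{6w,\ 208\,\varphi^*(u)+104\,W(u)\big\}.$$
By (G4), Lemma \ref{mean} and Markov's inequality,
\begin{equation}\label{smooth}
\PP(\ell_M(\xi)>t)\le\PP\Big(208\,\varphi^*(\xi)>\frac{3t}4\Big)+\PP\Big(104\,W(\xi)>\frac t4\Big)\le\frac{(1942+832)w}t .
\end{equation}

\emph{Step 2: approximation.} By Zorn's lemma, the set $\{(x,u):x\in K,\ u\in A(x)\}$ is contained in a set $\Gamma$ which is maximal among the monotone subsets of $K\times\R^n$. This set is closed. By (M1), for every $u$ we can choose $M(u)\in K$ with $(M(u),u)\in\Gamma$. By (M2), the choice is unique for all $u$ in a set $U$ of full measure. Since $\Gamma$ is closed and $K$ is compact, $M$ is continuous at every point of $U$. The maps
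$$M_j(u):=\E\,M(u+\xi/j),\qquad j\ge1,$$
are smooth and monotone, have bounded Jacobians, take values in $K$, and converge to $M$ on $U$.

Let $u\in U$ satisfy $\kappa(u)>t$. There is then a pair $(x,u')\in\Gamma$ with
$$\|x-M(u)\|>t\|u'-u\|.$$
As $U$ is dense, there are points $u_i\in U\setminus\{u'\}$ converging to $u'$ such that $e_i=(u_i-u')/\|u_i-u'\|$ converges to the unit vector in the direction of $x-M(u)$. Monotonicity gives $\langle M(u_i)-x,e_i\rangle\ge0$, whence
$$\liminf_{i\to\infty}\|M(u_i)-M(u)\|\ge\|x-M(u)\| .$$
So $\|M(u_i)-M(u)\|>t\|u_i-u\|$ for some $i$. Both points lie in $U$, and therefore $\ell_{M_j}(u)>t$ for all large $j$. Fatou's lemma and \eqref{smooth} conclude the proof.
\end{proof}

\begin{remark}\label{cov}
By conditioning, Theorem \ref{main} remains true if $A$ is random and independent of $v$, and if $v$ is Gaussian with covariance $\Sigma\succeq\sigma^2I$.
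\end{remark}

\subsection{Quadratic Growth in the Optimization Case}\label{subQG}
When there is an objective function, a different argument gives the exact constant. It does not require convexity.

\begin{theorem}[Smoothed quadratic growth]\label{growth}
Let $K$ be compact, let $F\colon\R^n\to\left]-\infty,+\infty\right]$ be lower semicontinuous and finite somewhere on $K$, and let $v=\bar v+\sigma\xi$. Then
$$\PP\big(\mu(v)<\mu\big)\le\frac{\mu\,w(K)}\sigma\qquad\text{for all }\mu>0 .$$
\end{theorem}
\begin{proof}
Let $\psi$ equal $F-\frac\mu2\|\cdot\|^2$ on $K$ and $+\infty$ elsewhere, and let $h$ be its convex envelope. Since $\psi$ is lower semicontinuous with bounded domain, $h$ is proper and lower semicontinuous. Moreover, each $x\in\dom h$ is a convex combination $\sum_i\theta_ix_i$ with $\theta_i>0$ and $h(x)=\sum_i\theta_i\psi(x_i)$ \cite[Corollary 3.47]{RW}. Let $M(u)$ be the minimizer of the $\mu$-strongly convex function
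$$h+\tfrac\mu2\|\cdot\|^2-\langle u,\cdot\rangle,$$
which lies below $F_u$ on $K$. The map $M$ is monotone and Lipschitz, with values in the convex hull of $K$.

Let $x=M(u)$. If $h(x)=\psi(x)$, strong convexity gives $\mu(u)\ge\mu$. Otherwise one of the points $x_i$ above, say $x_1$, differs from $x$. The vector $p=u-\mu x$ is a subgradient of $h$ at $x$. Since $\sum_i\theta_ih(x_i)\le h(x)$, the corresponding affine minorant touches $h$ at every $x_i$. Thus $p$ is a subgradient of $h$ along the whole segment $[x,x_1]$, which means that
$$M\big(u+\mu\theta(x_1-x)\big)=x+\theta(x_1-x)\qquad\text{for }\theta\in[0,1].$$
If $M$ is differentiable at $u$, then $\langle DM(u)e,e\rangle=1/\mu$ for a unit vector $e$, and monotonicity gives $\dv M(u)\ge1/\mu$. By Rademacher's theorem, Markov's inequality and (G1),
$$\PP(\mu(v)<\mu)\le\mu\,\E\dv M(v)=\frac\mu\sigma\,\E\langle M(v),\xi\rangle\le\frac{\mu\,w(K)}\sigma .\qedhere$$
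\end{proof}

Linear programming shows that neither theorem can be improved, except for the absolute constant in the first.

\begin{proposition}[Optimality]\label{optimal}
Let $K$ be a polytope, $A=N_K$, $F=0$ and $v=\sigma\xi$. Then
$$\liminf_{t\to\infty}\,t\,\PP(\kappa(v)>t)\ge\frac{2w(K)}\sigma,\qquad
\lim_{\mu\to0}\frac{\PP(\mu(v)<\mu)}\mu=\frac{w(K)}\sigma .$$
\end{proposition}
\begin{proof}
Assume $\sigma=1$ by scaling. The normal cones at the vertices tile $\R^n$. Each edge $[x,x']$ corresponds to a common facet $S_{xx'}$ of $N_K(x)$ and $N_K(x')$, which is orthogonal to $x-x'$. The divergence theorem on each cone gives
$$w(K)=\sum_{x\text{ vertex}}\int_{N_K(x)}\langle x,u\rangle\gamma(u)\,du=\sum_{[x,x']\text{ edge}}\|x-x'\|\int_{S_{xx'}}\gamma .$$
Choose a compact subset of the relative interior of each facet. Thicken it orthogonally, on both sides, by less than $\|x-x'\|/t$. For large $t$ the resulting slabs are disjoint, and each lies in $N_K(x)\cup N_K(x')$. On such a slab $\kappa>t$, because both $x$ and $x'$ are solutions at the nearest point of the facet. Computing the measure of the slabs to first order, and then exhausting the facets, gives the first assertion.

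If $v$ lies in the slab of half-width $\mu\|x-x'\|/2$, then $|\langle v,x-x'\rangle|<\frac\mu2\|x-x'\|^2$, and so $\mu(v)<\mu$. The same computation and Theorem \ref{growth} give the second assertion.
\end{proof}

Every compact convex set contains polytopes of nearly the same width. Hence $w(K)$ is the right quantity for each convex $K$.

\subsection{The Smoothed Complexity of EEG}\label{subCX}
Fix a compact set $K$ with $w=w(K)>0$. We say that a run of EEG is \emph{confined} if $K$ contains all the iterates $x_k$ and a solution $x^*$. This is automatic if $\dom g\subset K$. Under (C1) it also holds if $K$ is the ball of radius $2R$ about $x_0$ and there is a solution within distance $R$ of $x_0$.

\begin{theorem}[Complexity of EEG method]\label{complexity}
\leavevmode
\begin{description}
\item[(i)] With probability at least $1-\delta$, every confined run under (C1) satisfies
$$\|x_k-x^*\|^2\le\Big(1+\frac\eta5\Big(\frac{\alpha_-\sigma\delta}{3000\,w}\Big)^2\Big)^{-k}\|x_0-x^*\|^2,\qquad k\in\N .$$
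\item[(ii)] With probability at least $1-\delta$, every confined run under (C2) satisfies
$$F_v(x_k)-\min F_v\le\Big(1-\frac14\min\Big\{1,\frac{s\sigma\delta}w\Big\}\Big)^k\big(F_v(x_0)-\min F_v\big),\qquad k\in\N .$$
\item[(iii)] Assume (C2) and $\dom g\subset K$, and let $D=\diam K$. Then
$$\E\big[F_v(x_{2k})-\min F_v\big]\le\frac{8D^2w}{\sigma s^2k^2}+\frac{2D^2}{sk}\,e^{-k/4},\qquad k\ge1 .$$
\end{description}
\end{theorem}
\begin{proof}
Item (i) combines Theorem \ref{main} with Proposition \ref{contraction}, and item (ii) combines Theorem \ref{growth} with Proposition \ref{descent}.

For (iii), take $\theta=2/(k+2)$ in \eqref{desc}. By induction, $\Delta_k\le2D^2/(s(k+2))$ for $k\ge1$. Applying the linear rate to the next $k$ iterations gives
$$\Delta_{2k}\le\frac{2D^2}{sk}\big(e^{-ks\mu(v)/4}+e^{-k/4}\big).$$
For $a>0$, Theorem \ref{growth} gives $\E e^{-a\mu(v)}=\int_0^\infty ae^{-a\mu}\,\PP(\mu(v)<\mu)\,d\mu\le w/(\sigma a)$. Take $a=ks/4$.
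\end{proof}

With $s_k=\alpha_k=1/(2L)$, the number of iterations needed to halve the error is thus $O\big(1+(Lw/(\sigma\delta))^2\big)$ for inclusions, and $O\big(1+Lw/(\sigma\delta)\big)$ for minimization.

\begin{remark}\label{tail}
Minimize $-vx$ over $[0,1]$, with $v=\sigma\xi$, $x_0=0$ and $\alpha_k=s$. For $v>0$ we have $x_k=\min\{ksv,1\}$. The expected gap is of exact order $k^{-2}$, and halving the error takes at least $1/(2sv)$ iterations. So the order in (iii) is optimal, the factor $1/\delta$ in the iteration count of (ii) is necessary, and the expected number of iterations can be infinite.
\end{remark}

\section{Applications to Perturbed Data}\label{sec4}
In this section the matrices are also allowed to be perturbed, as in the model of Spielman and Teng \cite{ST}. An array is \emph{$\sigma$-perturbed} if it is the sum of an arbitrary fixed array, its center, and of independent centered Gaussian entries of variance $\sigma^2$.

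\subsection{Conic Programming}
Let $\C\subset\R^n$ be any closed convex cone, let $B\in\R^{m\times n}$ be nonzero, and consider
\begin{equation}\label{conic}
\min\{\langle c,x\rangle:\ Bx=b,\ x\in\C\}.
\end{equation}
A KKT pair $z^*=(x^*,y^*)$ is a solution of \eqref{P} with
$$A(x,y)=\big(N_\C(x)-B^Ty,\ Bx\big),\qquad v=(-c,b),\qquad L=\|B\| .$$
We run three methods from the origin, and write $z_k=(x_k,y_k)$ for their primal-dual iterates. The first is EEG with both step sizes equal to $\alpha=1/(2L)$. The second is PDHG,
$$x_{k+1}=\Pi_\C\big(x_k-\alpha(c-B^Ty_k)\big),\qquad y_{k+1}=y_k-\alpha\big(B(2x_{k+1}-x_k)-b\big).$$
The third, defined when $B$ is surjective, is ADMM with unit penalty, in its Douglas-Rachford form with $u_0=0$:
$$x_k=\Pi_\C(u_k),\qquad y_k=(BB^T)^{-1}\big(b-B(2x_k-u_k-c)\big),\qquad u_{k+1}=x_k-c+B^Ty_k .$$
We start with the analogue of Proposition \ref{contraction} for the last two methods.

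\begin{lemma}\label{splitting}
Let $z^*$ be a KKT pair, let $t>0$, and consider the condition
\begin{equation}\label{ebk}
\|z_k-z^*\|\le t\dist(v,A(z_k))\quad\text{for all }k.
\end{equation}
\begin{description}
\item[(i)] For PDHG, $\|z_k-z^*\|\le\sqrt3\,\|z^*\|$. Under \eqref{ebk}, the right side can be multiplied by $(1+(3Lt)^{-2})^{-k/2}$.
\item[(ii)] Suppose that $\|y\|\le\beta\|B^Ty\|$ for all $y$, and put $u^*=x^*-c+B^Ty^*$. For ADMM, $\|z_k-z^*\|\le(1+\beta)\|u^*\|$. Under \eqref{ebk}, the right side can be multiplied by $(1+((1+L^2)t)^{-2})^{-k/2}$.
\end{description}
\end{lemma}
\begin{proof}
(i) We use the proximal point form of PDHG \cite{HY}. The matrix $P=\left(\begin{smallmatrix}2LI&B^T\\B&2LI\end{smallmatrix}\right)$ has its eigenvalues in $[L,3L]$, and $P(z_k-z_{k+1})\in A(z_{k+1})-v$. With $\|z\|_P^2=\langle Pz,z\rangle$, monotonicity gives
$$\|z_{k+1}-z^*\|_P^2+\|z_k-z_{k+1}\|_P^2\le\|z_k-z^*\|_P^2 .$$
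Condition \eqref{ebk} gives $\|z_{k+1}-z^*\|_P\le3Lt\|z_k-z_{k+1}\|_P$. Both claims follow.

(ii) The map $u_k\mapsto u_{k+1}$ is a Douglas-Rachford operator, hence firmly nonexpansive \cite{BC}. At $u^*$ the recursion returns $x^*$, $y^*$ and $u^*$. Therefore
$$\|u_{k+1}-u^*\|^2+\|u_k-u_{k+1}\|^2\le\|u_k-u^*\|^2 .$$
Since $\Pi_\C$ and $2\Pi_\C-I$ are nonexpansive, both $\|x_k-x^*\|$ and $\|B^T(y_k-y^*)\|$ are at most $\|u_k-u^*\|$. Thus $\|z_k-z^*\|\le(1+\beta)\|u_k-u^*\|$. Next,
$$u_k-u_{k+1}\in N_\C(x_k)+c-B^Ty_k,\qquad B(u_k-u_{k+1})=Bx_k-b .$$
Under \eqref{ebk} we obtain
$$\|u_{k+1}-u^*\|\le\sqrt{1+L^2}\,\|z_k-z^*\|\le(1+L^2)\,t\,\|u_k-u_{k+1}\|,$$
which finishes the proof.
\end{proof}

We next show that perturbing $B$ rules out very large solutions.

\begin{lemma}[Size of solutions]\label{size}
Let $(B,b,c)$ be $\sigma$-perturbed, with $\sigma\le1$ and with each of the three centers of norm at most $1$. Put
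$$\Lambda=1+\sqrt{3(mn+m+n)/\delta},\qquad \rho=\frac{\sigma\delta}{48(m+1)^2(n+1)^{1/4}},\qquad H=\frac{\sqrt m}\rho .$$
With probability at least $1-2\delta/3$, we have $\|B\|,\|b\|,\|c\|\le\Lambda$, and the existence of a KKT pair $z^*$ implies
$$\|z^*\|\le5H^3\Lambda^3,\qquad \|y\|\le2H^2\Lambda\|B^Ty\|\quad\text{for all }y .$$
\end{lemma}
\begin{proof}
By Markov's inequality, the bounds on the data fail with probability at most $\delta/3$.

\emph{Step 1: one vector and one cone.} Let $Q\ne\{0\}$ be a closed convex cone with polar $Q^\circ$. Say that a vector $a$ is \emph{clear} of $Q$ if both $a$ and $-a$ are at distance at least $\rho$ from $\bd Q^\circ$. In this case there are two possibilities.
\begin{description}
\item[(a)] One of $\pm a$ belongs to $Q^\circ$. Then the ball of radius $\rho$ about it does too, so $|\langle a,x\rangle|\ge\rho\|x\|$ on $Q$.
\item[(b)] Neither does. Since $\dist(a,Q^\circ)=\max\{\langle a,x\rangle:x\in Q,\ \|x\|\le1\}$, there are unit vectors $x_\pm\in Q$ with $\pm\langle a,x_\pm\rangle\ge\rho$.
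\end{description}
If $\langle a,\cdot\rangle$ vanishes at a nonzero point of $Q$, then (b) holds. If it does not, then the inequality in (a) holds in both cases. Indeed, in case (b), if $x\in Q$ and $\langle a,x\rangle>0$, then $x+\theta x_-$ is orthogonal to $a$ for some $\theta>0$, which forces $x=-\theta x_-$. The other sign is symmetric.

\emph{Step 2: the good event.} Let $B_i$ consist of the first $i$ rows of $B$, and let $\C_i=\C\cap\ker B_i$, with $\C_0=\C$. Consider the pairs $(E,Q)$ given by $(B_i,\C)$ for $1\le i\le m$, and by $([B,-b],\C\times\R_+)$. We require each row of $E$ to be clear of the intersection of $Q$ with the kernels of the other rows, unless this intersection is $\{0\}$. We also require $c$ to be clear of $\C_m$, unless $\C_m=\{0\}$. These are at most $(m+1)^2$ requirements, and in each the vector is independent of the cone. By (G5), they all hold with probability at least $1-\delta/3$.

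On this event, if $Q\cap\ker E\ne\{0\}$ for one of the pairs, then (b) applies to each row of $E$. Taking nonnegative combinations of the resulting vectors, we see that
\begin{equation}\label{onto}
\text{every vector $u$ equals $Ex$ for some $x\in Q$ with }\|x\|\le\|u\|_1/\rho\le H\|u\| .
\end{equation}

\emph{Step 3: the bounds.} Suppose that $z^*$ exists. Then $(x^*,1)\in\ker[B,-b]$, so \eqref{onto} holds for this matrix. With $u=b$ we get $(x,\theta)\in\C\times\R_+$ such that $Bx=(1+\theta)b$. Hence $\bar x=x/(1+\theta)$ is feasible and $\|\bar x\|\le H\Lambda$.

Now let $u$ be any unit vector. Write $u=Bx-\theta b$ with $(x,\theta)\in\C\times\R_+$ of norm at most $H$. Then $u=B(x-\theta\bar x)$ and $\|x-\theta\bar x\|\le2H^2\Lambda$, which proves the claim on $B^T$. The KKT conditions give $\langle y^*,u\rangle\le\langle c,x\rangle-\theta\langle c,x^*\rangle$, so
$$\|y^*\|\le H\Lambda(1+\|x^*\|).$$

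It remains to bound $x^*$, which we may suppose nonzero. Let $i$ be the largest index with $\C_i\ne\{0\}$. By \eqref{onto}, there is $e\in\C$ with $\|e\|\le H\Lambda$ and $x^*+e\in\C_i$; take $e=0$ if $i=0$. If $i<m$, row $i+1$ of $B$ does not vanish on $\C_i\setminus\{0\}$, and Step 1 gives $\rho\|x^*+e\|\le\Lambda+H\Lambda^2$. If $i=m$, then $\langle c,\cdot\rangle\ge0$ on $\C_m$ by the KKT conditions, and (a) gives
$$\rho\|x^*+e\|\le\langle c,x^*+e\rangle\le\langle c,\bar x+e\rangle\le2H\Lambda^2 .$$
In both cases $\|x^*\|\le3H^2\Lambda^2$. Hence $\|y^*\|\le4H^3\Lambda^3$, and the bound on $z^*$ follows.
\end{proof}

\begin{theorem}[Smoothed complexity of conic programming]\label{conicthm}
Let $\C$ be any closed convex cone.
\begin{description}
\item[(i)] Let $B\ne0$ be fixed, let $(b,c)$ be $\sigma$-perturbed, and let $R>0$. With probability at least $1-\delta$, if \eqref{conic} has a KKT pair $z^*$ with $\|z^*\|\le R$, then EEG and PDHG satisfy $\|z_k-z^*\|\le\varepsilon R$ for all $\varepsilon$ and all
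$$k\ge C_0\Big(1+\frac{(m+n)\|B\|^2R^2}{\sigma^2\delta^2}\Big)\log\frac2\varepsilon ,$$
where $C_0$ is an absolute constant.
\item[(ii)] There is a polynomial $\mathcal P$, independent of $\C$ and of the centers, with the following property. Let $(B,b,c)$ be as in Lemma \ref{size}. With probability at least $1-\delta$, if \eqref{conic} has a KKT pair $z^*$, then it is unique, and EEG, PDHG and ADMM satisfy $\|z_k-z^*\|\le\varepsilon$ for all $\varepsilon$ and all
$$k\ge\mathcal P(m,n,1/\sigma,1/\delta)\,\log(2/\varepsilon).$$
\end{description}
\end{theorem}
\begin{proof}
(i) By Proposition \ref{contraction} and Lemma \ref{splitting}, the iterates stay in the ball $K$ of radius $3R$ about the origin. We have $w(K)\le3R\sqrt{m+n}$. Theorem \ref{main} gives \eqref{ebk} with $t=9000R\sqrt{m+n}/(\sigma\delta)$, and the same two results give the rate.

(ii) Put $R=5H^3\Lambda^3$, and let $K$ be the ball of radius $10H^2\Lambda^2R$ about the origin. This ball is deterministic. On the event of Lemma \ref{size}, all KKT pairs have norm at most $R$. If one exists, then $\|u^*\|\le3\Lambda R$ and we can take $\beta=2H^2\Lambda$ in Lemma \ref{splitting}. So the iterates of the three methods stay in $K$. Apply Theorem \ref{main} conditionally on $B$. With probability at least $1-\delta/3$, we have $\kappa(v)\le t:=9000\,w(K)/(\sigma\delta)$. This gives uniqueness and \eqref{ebk}. The numbers $\Lambda$, $H$, $R$ and $t$ are polynomially bounded in $m$, $n$, $1/\sigma$ and $1/\delta$. Proposition \ref{contraction} and Lemma \ref{splitting} conclude the proof.
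\end{proof}

\subsection{Norm Regularized Least Squares}
Let $\Omega$ be a norm on $\R^n$, normalized so that $\Omega\ge\|\cdot\|$. Examples are the one norm, group norms and the nuclear norm. For $\lambda>0$ and $\|b\|=1$, consider the minimization of
$$F(x)=\tfrac12\|Bx-b\|^2+\lambda\,\Omega(x),\qquad L=\|B\|^2 .$$
Here only the design matrix is perturbed, and there is no linear term. We apply Theorem \ref{main} to the dependence of the optimal value on the data.

\begin{theorem}[Smoothed complexity of regularized least squares]\label{lasso}
Let $B$ be $\sigma$-perturbed, and put
$$R=\frac1{2\lambda},\qquad r=\sqrt n+\sqrt{2\log(2/\delta)},\qquad t=\frac{6000\sqrt n}\delta\Big(R^2(r+1)+\frac R\sigma\Big),\qquad \mu=\frac{\min\{1,\lambda^2/L\}}{16\,t}.$$
With probability at least $1-\delta$, the function $F$ has a unique minimizer $x^*$, and
$$F(x)-F(x^*)\ge\frac\mu2\|x-x^*\|^2\quad\text{whenever }F(x)\le F(0).$$
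On this event, EEG from the origin with $s=1/(2L)$, with constant step size or exact line search, reaches $F(x_k)-F(x^*)\le\varepsilon$ for all $k\ge4\max\{1,2L/\mu\}\log(1/\varepsilon)$.
\end{theorem}
\begin{proof}
The vector $a=B^Tb$ is Gaussian with covariance $\sigma^2I$; let $\bar a$ be its mean. It is independent of $B'=(I-bb^T)B$, on which we condition. For $\Omega(x)\le R$ and $u\in\R^n$, define
$$\psi_x(u)=\frac{R^2}2\|u-\bar a\|^2-\frac12(1-\langle u,x\rangle)^2-\frac12\|B'x\|^2-\lambda\Omega(x),\qquad \Psi=\max_{\Omega(x)\le R}\psi_x .$$
Each $\psi_x$ is convex, because $\|x\|\le R$, and
$$\nabla\psi_x(u)=R^2(u-\bar a)+(1-\langle u,x\rangle)\,x .$$
If $x$ attains the maximum at $u$, comparison with $x=0$ gives $|1-\langle u,x\rangle|\le1$. The set $\partial\Psi(u)$ is the convex hull of the corresponding gradients. For $\|u-\bar a\|\le\sigma(r+1)$, it therefore lies in the ball $K$ of radius $R^2\sigma(r+1)+R$ about the origin.

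Apply Theorem \ref{main} to the monotone operator $(\partial\Psi)^{-1}$ on $K$, and (G2) to the norm. With probability at least $1-\delta$, we have $\kappa(a)\le t$ and $\|a-\bar a\|\le\sigma r$. We work on this event.

Let $x^*$ minimize $F$ and let $F(x)\le F(0)=\frac12$. Both points satisfy $\Omega\le R$. Put $\Delta=F(x)-F(x^*)$, and note that $\psi_{x^*}(a)=\Psi(a)$ and $\psi_x(a)=\Psi(a)-\Delta$. For $\|d\|\le\sigma$, every subgradient of $\Psi$ at $a+d$ is within $t\|d\|$ of $\nabla\psi_{x^*}(a)$. Integration along the segment gives
$$\psi_x(a)+\langle\nabla\psi_x(a),d\rangle\le\Psi(a+d)\le\Psi(a)+\langle\nabla\psi_{x^*}(a),d\rangle+\frac t2\|d\|^2 .$$
Write $\theta=1-\langle a,x\rangle$ and $\theta^*=1-\langle a,x^*\rangle$; both lie in $[-1,1]$. The vector $d=(\theta x-\theta^*x^*)/t$ has norm at most $2R/t\le\sigma$. With this choice we obtain
$$\|\theta x-\theta^*x^*\|^2\le2t\Delta .$$
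Since $F-\frac12\langle a,\cdot\rangle^2$ is convex and $x^*$ minimizes $F$, we also have $(\theta-\theta^*)^2\le2\Delta$. As $R^2\le t$,
$$|\theta^*|\,\|x-x^*\|\le\|\theta x-\theta^*x^*\|+R|\theta-\theta^*|\le2\sqrt{2t\Delta}.$$

It remains to bound $\theta^*=\langle b,b-Bx^*\rangle$ from below. If $\|Bx^*\|\le\frac12$, then $\theta^*\ge\frac12$. Otherwise, optimality of $x^*$ along its own ray gives
$$\theta^*=\|b-Bx^*\|^2+\lambda\Omega(x^*)\ge\frac\lambda{2\|B\|}.$$
This proves the growth inequality, and with it uniqueness. By Proposition \ref{descent}, the iterates stay in the initial sublevel set and converge at the stated rate.
\end{proof}

After conditioning and rescaling, this model includes the random instances used in the experiments of \cite{NPRS}.

\subsection{Matrix Games}
Consider the game $\min_x\max_y\,\langle x,By\rangle$, where $x$ and $y$ range over the unit simplices of $\R^m$ and $\R^n$. It is problem \eqref{P} with $v=0$, with $G(x,y)=(By,-B^Tx)$, and with $g$ the indicator function of the product $K$ of the simplices. The next statement gives explicit, low degree bounds in the setting of \cite{AS}.

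\begin{corollary}\label{games}
Let $B$ be $\sigma$-perturbed and let $N=\max\{m,n\}\ge2$. With probability at least $1-\delta$, the error bound constant of the game is $O(\sqrt{N\log N}/(\sigma\delta))$, and EEG with step sizes $1/(2\|B\|)$ comes within distance $\varepsilon$ of the equilibrium in
$$O\Big(\Big(1+\frac{\|B\|^2N\log N}{\sigma^2\delta^2}\Big)\log\frac2\varepsilon\Big)\quad\text{iterations.}$$
\end{corollary}
\begin{proof}
Write $B=\bar B+\sigma\Xi$. Let $\one$ be the vector of ones, and let $P$, $Q$ be the orthogonal projections onto $\one^\perp$ in $\R^m$ and $\R^n$. For $(x,y)\in K$ we have, up to multiples of $\one$,
$$\Xi y=P\Xi Qy+P\Xi\one/n,\qquad \Xi^Tx=Q\Xi^TPx+Q\Xi^T\one/m .$$
The arrays $P\Xi Q$, $P\Xi\one/n$ and $Q\Xi^T\one/m$ are independent, and the last two have covariances $P/n$ and $Q/m$. The normal cones to $K$ are invariant under translation along $(\one,0)$ and $(0,\one)$, so we may add independent Gaussian multiples of these two vectors. The operator of the game is therefore $A_0-v'$, where $A_0$ is the operator of the game $\bar B+\sigma P\Xi Q$, and $v'$ is an independent Gaussian vector with covariance at least $(\sigma^2/N)I$. Since $w(K)\le2\sqrt{2\log N}$, Remark \ref{cov} and Proposition \ref{contraction} apply.
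\end{proof}

\section{Conclusions}
We proved that a Gaussian shift gives every monotone operator a Lipschitz error bound on a given compact set, with a constant governed by the Gaussian width of that set and optimal up to an absolute factor. This yields explicit linear rates for EEG. It also yields polynomial smoothed complexity, in the high probability sense, for standard first order methods on conic programs, regularized least squares and matrix games.

The guarantees concern the perturbed instance, and their polynomial dependence on $1/\delta$ cannot be removed. We did not optimize the constant in Theorem \ref{main} or the polynomial in Theorem \ref{conicthm}(ii). For nonconvex objectives, Theorem \ref{growth} describes the global minimizer only, and we do not obtain a rate for the critical points that EEG may reach.

\begin{thebibliography}{99}\small

\bibitem{Kor} G. M. Korpelevich. The extragradient method for finding saddle points and other problems. \emph{Ekonomika i Matematicheskie Metody}, 12, 1976.

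\bibitem{CP} A. Chambolle and T. Pock. A first-order primal-dual algorithm for convex problems with applications to imaging. \emph{J. Math. Imaging Vision}, 40, 2011.

\bibitem{NPRS} T. P. Nguyen, E. Pauwels, \'E. Richard and B. W. Suter. Extragradient method in optimization: convergence and complexity. \emph{J. Optim. Theory Appl.}, 176, 2018. arXiv:1609.08177.

\bibitem{LT} Z.-Q. Luo and P. Tseng. Error bounds and convergence analysis of feasible descent methods: a general approach. \emph{Ann. Oper. Res.}, 46, 1993.

\bibitem{Tseng} P. Tseng. On linear convergence of iterative methods for the variational inequality problem. \emph{J. Comput. Appl. Math.}, 60, 1995.

\bibitem{BNPS} J. Bolte, T. P. Nguyen, J. Peypouquet and B. W. Suter. From error bounds to the complexity of first-order descent methods for convex functions. \emph{Math. Program.}, 165, 2017.

\bibitem{BT} A. Beck and M. Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. \emph{SIAM J. Imaging Sci.}, 2, 2009.

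\bibitem{Sturm} J. F. Sturm. Error bounds for linear matrix inequalities. \emph{SIAM J. Optim.}, 10, 2000.

\bibitem{BLT} J. M. Borwein, G. Li and M. K. Tam. Convergence rate analysis for averaged fixed point iterations in the presence of H\"older regularity. arXiv:1510.06823.

\bibitem{GPDO} N. Golowich, S. Pattathil, C. Daskalakis and A. Ozdaglar. Last iterate is slower than averaged iterate in smooth convex-concave saddle point problems. \emph{COLT}, 2020.

\bibitem{CSYZZ} K. Chen, D. Sun, Y. Yuan, G. Zhang and X. Zhao. ADMM fails to achieve an $O(K^{-1})$ ergodic KKT residual bound. arXiv:2608.16610, 2026.

\bibitem{Mignot} F. Mignot. Contr\^ole dans les in\'equations variationnelles elliptiques. \emph{J. Funct. Anal.}, 22, 1976.

\bibitem{Rock} R. T. Rockafellar. Generic linear convergence through metric subregularity in a variable-metric extension of the proximal point algorithm. \emph{Comput. Optim. Appl.}, 86, 2023.

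\bibitem{DIL} D. Drusvyatskiy, A. D. Ioffe and A. S. Lewis. Generic minimizing behavior in semialgebraic optimization. \emph{SIAM J. Optim.}, 26, 2016.

\bibitem{KJY} S. Kang, X. Jiang and H. Yang. Local linear convergence of the alternating direction method of multipliers for semidefinite programming under strict complementarity. Preprint, 2025.

\bibitem{Jiang} X. Jiang. Local linear convergence of the primal-dual hybrid gradient algorithm for semidefinite programming. arXiv:2607.08035, 2026.

\bibitem{DLY} L. Ding, H. Lu and J. Yang. On the local linear convergence of operator splitting methods for conic programming. arXiv:2608.16054, 2026.

\bibitem{ST} D. A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM}, 51, 2004.

\bibitem{AS} I. Anagnostides and T. Sandholm. Convergence of $\log(1/\epsilon)$ for gradient-based algorithms in zero-sum games without the condition number: a smoothed analysis. \emph{NeurIPS}, 2024.

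\bibitem{Xiong} Z. Xiong. High-probability polynomial-time complexity of restarted PDHG for linear programming. Preprint, 2025.

\bibitem{MVV} K. Mulmuley, U. V. Vazirani and V. V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 7, 1987.

\bibitem{BV} R. Beier and B. V\"ocking. Typical properties of winners and losers in discrete optimization. \emph{SIAM J. Comput.}, 35, 2006.

\bibitem{AA} G. Alberti and L. Ambrosio. A geometrical approach to monotone functions in $\R^n$. \emph{Math. Z.}, 230, 1999.

\bibitem{UZ} A. S. \"Ust\"unel and M. Zakai. \emph{Transformation of Measure on Wiener Space}. Springer, 2000.

\bibitem{Vitale} R. A. Vitale. The Wills functional and Gaussian processes. \emph{Ann. Probab.}, 24, 1996.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e. \emph{Fully Nonlinear Elliptic Equations}. American Mathematical Society, 1995.

\bibitem{DST} J. Dunagan, D. A. Spielman and S.-H. Teng. Smoothed analysis of condition numbers and complexity implications for linear programming. \emph{Math. Program.}, 126, 2011.

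\bibitem{DF} H. Debrunner and P. Flor. Ein Erweiterungssatz f\"ur monotone Mengen. \emph{Arch. Math.}, 15, 1964.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{Pisier} G. Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206. Springer, 1986.

\bibitem{Krengel} U. Krengel. \emph{Ergodic Theorems}. De Gruyter, 1985.

\bibitem{Ball} K. Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.}, 10, 1993.

\bibitem{RW} R. T. Rockafellar and R. J.-B. Wets. \emph{Variational Analysis}. Springer, 1998.

\bibitem{HY} B. He and X. Yuan. Convergence analysis of primal-dual algorithms for a saddle-point problem: from contraction perspective. \emph{SIAM J. Imaging Sci.}, 5, 2012.

\bibitem{BC} H. H. Bauschke and P. L. Combettes. \emph{Convex Analysis and Monotone Operator Theory in Hilbert Spaces}. Second edition, Springer, 2017.

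\end{thebibliography}
\end{document}
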